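\documentclass[11pt,leqno]{amsart}
\usepackage{amsthm,amssymb,amsmath,fullpage,hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\spec}{\operatorname{spec}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Unstable steady water waves without periodicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We ask which steady gravity waves in two dimensional water of finite depth can be spectrally stable, assuming neither periodicity, symmetry, decay, nor small amplitude. Over a flat bed we prove that the unstable spectrum is bounded if and only if the flow is uniform or a solitary wave. Thus solitary waves are the only nontrivial steady waves that can be stable. It follows that a steady flow past an obstacle is unstable unless its drag is zero or, up to sign, that of a hydraulic fall. We also prove that over a nowhere analytic ergodic bed, almost surely, every steady flow satisfying the Taylor sign condition is unstable. The proofs replace Floquet theory by Kotani's theory of ergodic Schr\"odinger operators. Stability forces certain limits of translates of the flow to be parametrized by meromorphic functions in the plane, and Nevanlinna theory shows that over a flat bed these limits are uniform.
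\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In the 1960s Benjamin and Feir \cite{BF} found that a Stokes wave in deep water is unstable to long modulations, and Bridges and Mielke \cite{BM} later proved this for large finite depth. Computations of McLean \cite{Mc} and of Deconinck and Oliveras \cite{DO} showed further unstable spectrum away from the origin, in shallow water as well. Hur and Yang \cite{HY} gave the first proof of such an instability, and conjectured that every Stokes wave of small amplitude is spectrally unstable. Berti, Corsi, Maspero, and Ventura \cite{BCMV} then found arbitrarily many unstable isolas at generic depths, and Yang \cite{Yang} completed a computer-assisted proof of the conjecture. Recently Rodrigues, Sun, and Yang \cite{RSY} proved spectral instability along the global bifurcation curves, outside an exceptional set of wave numbers and amplitudes, and Rodrigues and Sun \cite{RS} deduced nonlinear instability. Solitary waves behave differently. Pego and Sun \cite{PS} proved that small ones are linearly stable, and Tanaka's computations \cite{Tanaka} find instability only close to the highest wave (see also \cite{Lin}).

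These two families are not expected to exhaust the steady waves. Numerical and formal studies point to asymmetric, quasi-periodic, and spatially chaotic waves \cite{Zufiria,BMac,WZ}. There is also no reason to expect the waves behind a large obstacle to become periodic, and flows over an irregular bed are not periodic at all. The instability proofs for wave trains cited above do not reach such flows. They rely on Floquet theory to produce colliding eigenvalues, and on a small amplitude expansion to show that a collision is unstable. Our purpose is to decide which steady flows can be stable without first knowing what the steady flows are.

We consider all bounded classical steady flows of finite depth. Over a flat bed we prove the following dichotomy (Theorem~\ref{thm:main}). Either the flow is uniform or a solitary wave, and then its unstable spectrum is bounded, or its spectrum contains a sequence $\lambda_j$ with
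\[
|\im\lambda_j|\to\infty\quad\text{and}\quad \re\lambda_j\geq\exp(-N|\im\lambda_j|^{1/2})
\]
for some $N$. In particular, \emph{a spectrally stable steady wave is uniform or solitary}. Periodic waves fall under the second alternative, without exceptional parameters. For flow past an obstacle of any size we deduce that \emph{wave resistance implies instability}: a stable flow exerts no drag, or exactly the drag of a transition between conjugate uniform streams (Corollary~\ref{cor:drag}). Finally, Yih \cite{Yih} argued by a resonance calculation that flow over a sinusoidal bed is unstable. We prove that over a nowhere analytic random bed, almost surely, all steady flows satisfying the Taylor sign condition are unstable (Theorem~\ref{thm:rough}).

In Section~\ref{sec:problem} we pass to the plane of the complex potential. In Section~\ref{sec:spec} we write the spectral problem as a scalar equation. If the multiplier $k\tanh k$ in it is replaced by $k$, it becomes exactly a Schr\"odinger equation with a real potential, conjugated by an exponential weight. In Section~\ref{sec:high} we show that this replacement makes an exponentially small error at high frequency. We conclude that, in the absence of unstable spectrum, the Lyapunov exponent of the Schr\"odinger equation is extremely small. The link between such a conjugation, nonreal spectrum, and the Lyapunov exponent is familiar from the Hatano--Nelson model \cite{HN,GK}.

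In Section~\ref{sec:mero} we use an identity of Kotani \cite{Kotani} to show that almost every limit of translates of the potential is reflectionless, up to an error that decays faster than any exponential. Potentials that are exactly reflectionless at high energy are known to be analytic and very rigid; see \cite{HMR,Kotani2} and the work of Marchenko discussed there. We show that the approximate property suffices for meromorphic continuation to the whole plane, and we transfer this to the flow. In Section~\ref{sec:rigid} we prove that a recurrent flow of this kind over a flat bed is uniform. The main tool there is an auxiliary function of the type introduced by Steinmetz \cite{Steinmetz}. Section~\ref{sec:thms} contains the theorems. No coupling coefficient is computed at any point.

We do not decide which solitary waves are stable. Nor do we treat infinite depth, waves with a corner, or nonlinear instability.

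\section{The water wave problem}\label{sec:problem}

We consider a two dimensional, incompressible, inviscid, and irrotational flow under gravity, without surface tension, in a frame where it is steady. We choose units so that the density, the gravitational acceleration, and the volume flux equal $1$. Fix $\theta\in(0,1)$.

\begin{definition}[Steady flows]
A \emph{steady flow} consists of a bed $y=h(x)$ and a surface $y=\zeta(x)$, with finite $C^{2+\theta}(\R)$ norms and $\inf(\zeta-h)>0$, and a constant $r$, such that the bounded solution of
\[
\Psi_{xx}+\Psi_{yy}=0\quad\text{for $h<y<\zeta$},\qquad \Psi=-1\quad\text{at $y=h$},\qquad \Psi=0\quad\text{at $y=\zeta$}
\]
satisfies $\frac12|\nabla\Psi|^2+\zeta=r$ at $y=\zeta$. The bed is \emph{flat} if $h=0$. A flow over the flat bed is \emph{uniform} if $\zeta$ is constant. It is a \emph{solitary wave} if $\zeta$ is not constant and has the same limit at $\pm\infty$.
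\end{definition}

By Schauder estimates $\Psi$ is bounded in $C^{2+\theta}$. The Hopf lemma, applied also to limits of translates, and the maximum principle give $\inf\Psi_y>0$. Hence the complex potential $\Phi=\alpha+i\beta$, with $\beta=\Psi$, maps the fluid conformally onto the strip $-1<\beta<0$. We take $\alpha=0$ at the surface point with $x=0$. Let $z(\Phi)=x+iy$ be the inverse map and $W=1/z'$ the complex velocity. A prime always means $d/d\Phi$. Both $W$ and $1/W$ are bounded.

On the surface $\beta=0$ let
\begin{equation}\label{def:a}
w=\overline W,\qquad Y=Ww,\qquad J=1/Y,\qquad a=\frac{1+iYW'}{W}.
\end{equation}
Bernoulli's condition reads $Y=2r-2y$. Differentiating it, we obtain
\begin{equation}\label{eqn:Y}
Y'=i\Big(\frac1W-\frac WY\Big).
\end{equation}
The pressure is $P=r-y-\frac12|W|^2$. We have $\im a=y_\alpha+\frac12Y_\alpha=0$ and $\re a=-P_\beta$. Thus $a$ is real, and $\inf a>0$ is the \emph{Taylor sign condition}.

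\begin{lemma}\label{lem:analytic}
For some $\rho_0>0$, the functions $W^{\pm1}$, $Y^{\pm1}$, and $a$ extend to bounded holomorphic functions in $|\beta|<2\rho_0$. If the bed is flat, then $\inf a>0$ on $\beta=0$.
\end{lemma}

\begin{proof}
We follow Lewy \cite{Lewy}. The coefficients of \eqref{eqn:Y} are holomorphic below the real axis and continuous up to it. Picard iteration in half discs of a fixed radius extends $Y$ to a strip below the axis, with $Y^{\pm1}$ bounded. Schwarz reflection extends $Y$ above the axis, and there we put $W(\Phi)=Y(\Phi)/\overline{W(\overline\Phi)}$.

The pressure is bounded and superharmonic, and vanishes at $\beta=0$. On a flat bed $W$ is real, so $P_\beta=-1/W\leq-c<0$ there. The maximum principle gives $P\geq-c\beta$, whence $a\geq c$.
\end{proof}

The \emph{hull} $\Omega$ of a steady flow is the closure of the translates of $(h,\zeta)$ in $C^2_{\rm loc}(\R)$. It is compact and consists of steady flows with the same $r$. The bounds of Lemma~\ref{lem:analytic} are uniform on $\Omega$, and $W$, $Y$, $a$ depend continuously on the element of $\Omega$, locally uniformly in $\Phi$. A \emph{limit at $\pm\infty$} is a limit of $(h,\zeta)(\cdot+x_j)$ with $x_j\to\pm\infty$. A flow is \emph{recurrent} if it is one of its own limits at $+\infty$.

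\begin{lemma}\label{lem:solitary}
If a flow over the flat bed has a uniform flow among its limits at $+\infty$, and also among its limits at $-\infty$, then it is uniform or a solitary wave.
\end{lemma}

This is essentially the case of equality in the Benjamin--Lighthill inequalities, studied by Lokharu \cite{Lokharu}. A direct proof is in Appendix~\ref{A:solitary}.

\section{The spectral stability problem}\label{sec:spec}

\subsection{The linearized problem}

Let $n$ be the normal displacement of the surface, and let $\psi$ be the perturbation of the velocity potential, evaluated on the undisturbed surface. With $\ell$ the arc length and $\nu$ the outer normal, the linearized kinematic and dynamic conditions are (see \cite{Lannes,Lin})
\[
n_t+(|W|n)_\ell=\psi_\nu,\qquad \psi_t+|W|\psi_\ell-P_\nu n=0.
\]
Here $\partial_\ell=|W|\partial_\alpha$ and $\partial_\nu=|W|\partial_\beta$. Let $D=-i\partial_\alpha$. For any bed, the Dirichlet--Neumann operator of the strip is $G=D\tanh D$. Thus $\eta=|W|n$ and $\psi$ satisfy
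\[
\partial_t\begin{pmatrix}\eta\\ \psi\end{pmatrix}=\cL\begin{pmatrix}\eta\\ \psi\end{pmatrix},\qquad
\cL=\begin{pmatrix}-Y\partial_\alpha&YG\\-a&-Y\partial_\alpha\end{pmatrix}.
\]
We regard $\cL$ as an operator on $L^2(\R)^2$ with domain $H^1(\R)^2$. Its spectrum is symmetric about the real axis.

\subsection{Spectral stability and instability}

\begin{definition}[Stability and instability]\label{def:stable}
A steady flow is \emph{spectrally stable} if $\spec(\cL)$ does not meet $\re\lambda>0$. It is \emph{unstable at high frequency} if there are $N>0$ and $\lambda_j\in\spec(\cL)$ such that
\[
|\im\lambda_j|\to\infty\quad\text{and}\quad\re\lambda_j\geq\exp(-N|\im\lambda_j|^{1/2}).
\]
It is \emph{quiet} if it is not unstable at high frequency.
\end{definition}

A flow whose unstable spectrum is bounded, in particular a stable flow, is quiet.

\begin{lemma}\label{lem:hull}
The spectrum of each element of $\Omega$ is contained in that of the original flow.
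\end{lemma}

\begin{proof}
Let $\lambda\notin\spec(\cL)$. Let $\cL_j$ be translates of $\cL$ whose coefficients converge locally uniformly to those of $\cL_\infty$. The estimate $\|X\|_{H^1}\leq C\|(\lambda-\cL_j)X\|_{L^2}$ passes to the limit, so $\lambda-\cL_\infty$ is injective. A weak $H^1$ limit of $(\lambda-\cL_j)^{-1}F$ solves $(\lambda-\cL_\infty)X=F$, so it is surjective.
\end{proof}

From here through Section~\ref{sec:rigid} we assume $\inf a>0$, and we decrease $\rho_0$ so that $\re a$ and $\re J$ have positive lower bounds in $|\beta|\leq\rho_0$. Write
\[
\lambda=-i\sigma,\qquad \sigma=\sigma_0+i\eps,
\]
so that $\eps=\re\lambda$. Let $b=1/(aJ)$ and $\Lambda=\lambda J+\partial_\alpha=i(D-\sigma J)$. The equation $(\lambda-\cL)(\eta,\psi)=(F_1,F_2)$ is equivalent to $\eta=b(JF_2-\Lambda\psi)$ and $\bT\psi=JF_1-\Lambda(F_2/a)$, where
\[
\bT=\bT(\sigma)=(D-\sigma J)\,b\,(D-\sigma J)-G.
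\]
This operator is elliptic, and it becomes coercive when a large constant is added. So it is invertible from $H^1$ to $H^{-1}$ exactly when it is invertible from $H^2$ to $L^2$. It follows that
\begin{equation}\label{eqn:equiv}
-i\sigma\notin\spec(\cL)\quad\text{if and only if}\quad\bT(\sigma):H^2\to L^2\text{ is invertible}.
\end{equation}
The same criterion, and hence the same spectrum, results if $\cL$ acts on $L^2\times H^{1/2}$.

\subsection{The Schr\"odinger operator}

We split
\[
\bT=\bT_0+E,\qquad \bT_0=(D-\sigma J)\,b\,(D-\sigma J)-D,\qquad E=D-G=\frac{2D}{1+e^{2D}}.
\]
Define $\tau$, $s$, and $\xi$, all vanishing at $\alpha=0$, by
\[
d\tau=J\,d\alpha,\qquad ds=a\,d\tau,\qquad d\xi=a^{1/2}\,d\tau.
\]
Thus $\tau$ is the travel time of a surface particle. Let
\[
\varphi_\pm=a^{-1/4}e^{\pm is/2},\qquad \Theta=e^{i\sigma\tau}/\varphi_-,\qquad
H=-\partial_\xi^2+q,\qquad q=a^{1/4}(a^{-1/4})_{\xi\xi}-\tfrac14a.
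\]
The potential $q$ is real and bounded, together with its derivatives. Conjugation by $e^{i\sigma\tau+is/2}$ turns $\bT_0$ into $-aJ(\partial_s^2+\frac14+\sigma/a)$. The Liouville transformation from $s$ to $\xi$ then gives
\begin{equation}\label{eqn:liouville}
\bT_0(\Theta f)=J\Theta\,(H-\sigma)f.
\end{equation}
When $\sigma=0$ the operator $\bT_0$ annihilates constants. Hence $H\varphi_-=0$, and $H\varphi_+=0$ by conjugation.

For $\eps>0$ let $f_\pm$ be the Weyl solutions, that is, the nonzero solutions of $Hf=\sigma f$ that are square integrable near $\pm\infty$. The Weyl functions $m_\pm=\pm(f_\pm)_\xi/f_\pm$ are holomorphic in $\sigma$, and
\begin{equation}\label{eqn:flux}
|f_+|^2\im m_+=\eps\int_\xi^\infty|f_+|^2,\qquad |f_-|^2\im m_-=\eps\int_{-\infty}^\xi|f_-|^2.
\end{equation}

\section{The spectrum at high frequency}\label{sec:high}

In this section $\sigma_0$ is large and $\eps\geq0$. The positive constants $c$, $C$ and the required size of $\sigma_0$ are uniform on $\Omega$.

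\subsection{Exponential weights}

For $|\kappa|\leq1$ let $H^j_\kappa=e^{\kappa\alpha}H^j$ and $L^2_\kappa=e^{\kappa\alpha}L^2$. For each operator $A$ below, $A_\kappa=e^{-\kappa\alpha}Ae^{\kappa\alpha}$ is obtained by replacing $D$ with $D-i\kappa$. It is holomorphic in $\kappa$ for $|\re\kappa|<\pi/2$, and a change of $\im\kappa$ is a unitary conjugation.

As in \cite{CT}, \emph{if $A:H^2_\kappa\to L^2_\kappa$ is invertible for all $\kappa$ in an interval, then the inverses agree on common data.} Indeed, $e^{\kappa\alpha}A_\kappa^{-1}e^{-\kappa\alpha}F$ is holomorphic in $\kappa$ and independent of $\im\kappa$, hence constant.

The operator $\bT$ fails to be elliptic, with $\sigma_0$ as a large parameter, only at frequencies near $\sigma_0J$, and there the symbol of $E$ is exponentially small. To use this, let
\[
k_*=\tfrac12\sigma_0\inf J,\qquad Q=\sigma_0^2\,(1+e^{k_*-D})^{-1}.
\]
Recall that $e^{-\rho D}F=F(\cdot+i\rho)$.

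\begin{lemma}\label{lem:agmon}
There are $\delta\in(0,1)$ and $\rho\in(0,\min(1,\rho_0))$ such that, for $\eps\leq\delta\sigma_0$ and $|\kappa|\leq1$, the operators $\bT+Q$ and $\bT_0+Q$ from $H^2_\kappa$ to $L^2_\kappa$ have inverses of norm at most $C$. If $F$ and $e^{-\rho D}F$ lie in $L^2_\kappa$, then
\begin{equation}\label{eqn:agmon}
\|E(\bT+Q)^{-1}F\|_{H^1_\kappa}\leq C\|e^{-\rho D}F\|_{L^2_\kappa}.
\end{equation}
The operator $\bM=E(\bT+Q)^{-1}Q$ maps $L^2_\kappa$ to $H^1_\kappa$ with norm at most $Ce^{-c\sigma_0}$. For $\psi\in H^1$,
\begin{equation}\label{eqn:pointwise}
|\bM\psi(\alpha)|\leq Ce^{-c\sigma_0}\sup_{\alpha_1}e^{-|\alpha-\alpha_1|/2}|\psi(\alpha_1)|.
\end{equation}
\end{lemma}

\begin{proof}
Let $\|\phi\|_*^2=\|D\phi\|^2+\sigma_0^2\|\phi\|^2$, and let $\Pi$ be the projection onto frequencies below $k_*$. Then
\[
k_*\|\Pi\phi\|^2\leq((\sigma_0J-D)\Pi\phi,\Pi\phi)\leq\big(\|(D-\sigma_0J)\phi\|+C\sigma_0\|(1-\Pi)\phi\|\big)\|\Pi\phi\|.
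\]
The symbol of $Q_\kappa$ has nonnegative real part, which is at least $\sigma_0^2/4$ above $k_*$. Therefore
\[
\|b^{1/2}(D-\sigma_0J)\phi\|^2+\re(Q_\kappa\phi,\phi)\geq c\|\phi\|_*^2.
\]
Let $B(\omega)$ be $(\bT+Q)_\kappa$ with $J$ and $b$ evaluated at $\alpha+\omega$, where $|\im\omega|\leq\rho$. After a real translation, $\re(B(\omega)\phi,\phi)$ differs from the left side above by at most $C(\delta+\rho+\sigma_0^{-1})\|\phi\|_*^2$. For small $\delta$ and $\rho$ the form is thus coercive. The Lax--Milgram theorem solves $B(\omega)\phi=F$ with $\sigma_0\|\phi\|_*\leq C\|F\|$, and the equation gives $\|\phi\|_{H^2}\leq C\|F\|$. The same proof applies to $\bT_0+Q$.

Suppose that $F$ and $e^{-\rho D}F$ lie in $L^2$. Then $B(\omega)^{-1}e^{i\omega D}F$ is holomorphic in $0<\im\omega<\rho$ and continuous up to the boundary. For real $\omega$ it equals $e^{i\omega D}B(0)^{-1}F$. Hence
\[
e^{-\rho D}B(0)^{-1}F=B(i\rho)^{-1}e^{-\rho D}F.
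\]
The symbol of $E_\kappa e^{\rho D}$ decays exponentially at both ends, which proves \eqref{eqn:agmon}. The symbol of $e^{-\rho D}Q_\kappa$ is bounded by $C\sigma_0^2e^{-\rho k_*}$, which gives the bound on $\bM$. For \eqref{eqn:pointwise}, cut $\psi$ into pieces supported on unit intervals, apply this bound to each piece with $\kappa=\pm1$, and sum.
\end{proof}

For a solution of $Hf=\sigma f$ put $k=\sqrt\sigma$ and $|f|_\sigma^2=|f|^2+|f_\xi|^2/|\sigma|$. The functions $A_\pm=\frac12(f\pm f_\xi/(ik))$ satisfy
\[
|f|_\sigma^2=2|A_+|^2+2|A_-|^2,\qquad (A_\pm)_\xi=\pm ikA_\pm\pm qf/(2ik).
\]
Hence
\begin{equation}\label{eqn:slow}
|\partial_\xi\log|f|_\sigma|\leq C(1+\eps)\sigma_0^{-1/2}.
\end{equation}
For $\eps\leq1$ we also obtain
\begin{equation}\label{eqn:osc}
f(\xi_1+\xi)=A_+(\xi_1)e^{i\sqrt{\sigma_0}\,\xi}+A_-(\xi_1)e^{-i\sqrt{\sigma_0}\,\xi}+O\big(\sigma_0^{-1/2}e^{|\xi|}|f|_\sigma(\xi_1)\big).
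\end{equation}
In that case the integral of $|f|^2$ over a unit interval is comparable to $|f|_\sigma^2$ at any point of it.

Fix $\kappa_0=\frac14\min(1,1/\sup J)$.

\begin{lemma}\label{lem:causal}
If $0\leq\kappa\leq1$, $\eps\leq\delta\sigma_0$, and $\kappa+\eps\geq\kappa_0/2$, then $\bT:H^2_\kappa\to L^2_\kappa$ has an inverse of norm at most $C\sigma_0^4$.
\end{lemma}

\begin{proof}
We solve $\bT_0\psi=F$ by \eqref{eqn:liouville} and variation of constants, integrating from $-\infty$. Since $|\Theta|=a^{1/4}e^{-\eps\tau}$, \eqref{eqn:slow} bounds the kernel, after conjugation by $e^{\kappa\alpha}$, by $Ce^{-c(\alpha-\alpha_1)}$ for $\alpha_1<\alpha$. For the same reason, $e^{-\kappa\alpha}(|\psi|+|\psi_\alpha|)$ is unbounded at $-\infty$ for each nonzero solution of $\bT_0\psi=0$. So $\bT_0$ is invertible. Its inverse has norm at most $C$ into $L^2_\kappa$, and at most $C\sigma_0^2$ into $H^2_\kappa$ by Lemma~\ref{lem:agmon}. Since $\bM$ is exponentially small, the same is true of $\bT_0+\bM$. The lemma follows from the identity
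\[
\bT=(\bT+Q)(\bT_0+Q)^{-1}(\bT_0+\bM).\qedhere
\]
\end{proof}

\subsection{Uniform flows and solitary waves}

\begin{proposition}\label{prop:solitary}
For a uniform flow or a solitary wave, $\spec(\cL)\cap\{\re\lambda>0\}$ is bounded.
\end{proposition}

\begin{proof}
By symmetry and \eqref{eqn:equiv}, we must invert $\bT$ when $\sigma_0\geq0$, $\eps>0$, and $|\sigma|$ is large. If $\eps\geq\delta\sigma_0$, then $\|\Lambda^{-1}\|\leq C/|\sigma|$ and $\|\partial_\alpha\Lambda^{-1}\|\leq C$ on $L^2$. Hence $\bT=-(1+G\Lambda^{-1}b^{-1}\Lambda^{-1})\Lambda b\Lambda$ is invertible. If $\kappa_0/2\leq\eps\leq\delta\sigma_0$, Lemma~\ref{lem:causal} applies with $\kappa=0$.

Let $0<\eps<\kappa_0/2$. The coefficients converge at $\pm\infty$, with their derivatives, to constants $b_\infty$ and $J_\infty$. The limit operator has symbol $b_\infty(k-\sigma J_\infty)^2-k\tanh k$. A zero with $-1\leq\im k\leq0$ would satisfy $|k-\sigma J_\infty|\leq C\sqrt{\sigma_0}$ and
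\[
\sigma J_\infty=k\pm(k\tanh k/b_\infty)^{1/2}.
\]
In that region the right side is real for real $k$ and has derivative $1+O(\sigma_0^{-1/2})$. Its imaginary part is thus nonpositive, contrary to $\eps>0$. So there is no such zero.

It follows that $b^{-1}\bT_\kappa:H^2\to L^2$ is a compact perturbation of an invertible operator, for $\kappa$ in an open strip containing $0\leq\re\kappa\leq\kappa_0$. It is invertible at $\kappa_0$ by Lemma~\ref{lem:causal}. By the analytic Fredholm theorem, the set of $\kappa$ where it is not invertible is discrete. This set is invariant under imaginary translations, so it is empty. Take $\kappa=0$.
\end{proof}

\subsection{Decay of the Weyl solution}

\begin{proposition}\label{prop:weyl}
There is $c_0>0$ with the following property. Let $e^{-c_0\sigma_0}\leq\eps\leq\kappa_0$, and suppose that $\bT(\sigma_0+it):H^2\to L^2$ is invertible for all $t\in[\eps,\kappa_0]$. Then the Weyl solution at $\sigma=\sigma_0+i\eps$ satisfies
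\[
\limsup_{\xi\to+\infty}\xi^{-1}\log|f_+|_\sigma\geq-C\eps.
\]
\end{proposition}

\begin{proof}
Put $U=|f_+|_\sigma$ and $V=|f_-|_\sigma$, with $U(0)=1$, and let $L=\sigma_0/\eps$. We suppose that
\begin{equation}\label{eqn:contra}
U^{1/2}e^{\eps\tau}\text{ is bounded for }\xi>0
\end{equation}
and derive a contradiction. This suffices, because $\tau\leq C\xi$ for $\xi>0$.

\emph{Step 1. The Green's function of $H$.} By \eqref{eqn:flux} and \eqref{eqn:osc}, the function $I(\xi)=\int_\xi^\infty U^2$ satisfies $cU^2\leq I\leq C\sqrt{\sigma_0}\,\eps^{-1}U^2$. Since $I_\xi=-U^2$, we get
\begin{equation}\label{eqn:Udecay}
U(\xi_2)\leq Le^{-(\xi_2-\xi_1)/L}U(\xi_1)\quad\text{for }\xi_1\leq\xi_2.
\end{equation}
Let $\mathcal W$ be the Wronskian of $f_+$ and $f_-$. From $|m_++m_-|^2\geq4\im m_+\im m_-$ and \eqref{eqn:flux},
\begin{equation}\label{eqn:wronskian}
c\eps UV\leq|\mathcal W|\leq|k|UV.
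\end{equation}
So the Green's function of $H-\sigma$ at the points $\xi_1\leq\xi_2$ is at most $LU(\xi_2)/U(\xi_1)$ in modulus. Write $[X]=\sup U^{1/2}|X|$. By \eqref{eqn:Udecay} the Green's operator has norm at most $L^4$ with respect to $[\,\cdot\,]$.

A solution of $Hf=\sigma f$ with $[f]<\infty$ vanishes. Indeed, by \eqref{eqn:Udecay} and \eqref{eqn:wronskian}, $U\to0$ and $U^{1/2}V\to\infty$ at $+\infty$, while $U\to\infty$ at $-\infty$. Therefore
\begin{equation}\label{eqn:green}
[f]\leq L^4[(H-\sigma)f]\quad\text{whenever }[f]<\infty.
\end{equation}

\emph{Step 2. A forced solution.} Let $X_0=e^{\pm i\sqrt{\sigma_0}\,\xi}e^{-\alpha^2}$. By \eqref{eqn:osc} we can choose the sign so that
\begin{equation}\label{eqn:source}
\Big|\int f_+X_0\,d\xi\Big|\geq c.
\end{equation}
Let $F=J\Theta X_0$. Since $\im\tau(\alpha+i\rho)\geq c$, for $|\kappa|\leq1$ we have
\[
\|F\|_{L^2_\kappa}\leq C,\qquad \|e^{-\rho D}F\|_{L^2_\kappa}\leq Ce^{-c\sigma_0}.
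\]
Keep $F$ fixed. For $\eps\leq t\leq\kappa_0$, the equation $\bT(\sigma_0+it)\psi=F$ has a solution in $H^2$ by hypothesis, and one in $H^2_{\kappa_0}$ by Lemma~\ref{lem:causal}. Both are analytic in $t$. They agree for $t\geq\kappa_0/2$, because then $\bT$ is invertible for all $\kappa\in[0,\kappa_0]$. So they agree at $t=\eps$. We have found $\psi\in H^2$ with
\begin{equation}\label{eqn:upstream}
\bT(\sigma)\psi=F,\qquad |\psi|+|\psi_\alpha|\leq C\sigma_0^4e^{\kappa_0\alpha}.
\end{equation}
Now $\psi=(\bT+Q)^{-1}(Q\psi+F)$. By \eqref{eqn:pointwise}, and by \eqref{eqn:agmon} with $\kappa=\pm1$,
\begin{equation}\label{eqn:Epsi}
|E\psi(\alpha)|\leq Ce^{-c\sigma_0}\Big(e^{-|\alpha|}+\sup_{\alpha_1}e^{-|\alpha-\alpha_1|/2}|\psi(\alpha_1)|\Big).
\end{equation}

\emph{Step 3. The contradiction.} By \eqref{eqn:liouville}, $f=\psi/\Theta$ satisfies
\[
(H-\sigma)f=X_0-X_1,\qquad X_1=E\psi/(J\Theta).
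\]
By \eqref{eqn:slow}, $U\leq e^{\kappa_0|\alpha|/2}$. Together with \eqref{eqn:contra}, \eqref{eqn:upstream}, and $\psi\in H^2$, this shows that $[f]+[f_\xi]<\infty$, and that the Wronskian of $f$ and $f_+$ tends to zero at $\pm\infty$. Hence
\begin{equation}\label{eqn:pairing}
\int f_+X_0\,d\xi=\int f_+X_1\,d\xi.
\end{equation}
The logarithm of $U^{1/2}e^{\eps\tau}$ has Lipschitz constant at most $1/2$ in $\alpha$. So \eqref{eqn:Epsi} gives $[X_1]\leq Ce^{-c\sigma_0}(1+[f])$. Recall that $L\leq\sigma_0e^{c_0\sigma_0}$. If $c_0$ is small, \eqref{eqn:green} yields $[f]\leq CL^4$. By \eqref{eqn:Udecay}, the region $\xi>0$ then contributes at most $CL^6e^{-c\sigma_0}$ to the right side of \eqref{eqn:pairing}.

For $\xi<0$, \eqref{eqn:upstream} and \eqref{eqn:Epsi} give $|f_+X_1|\leq C\sigma_0^4e^{-c\sigma_0}e^{\kappa_0\alpha/2}$. Thus, for small $c_0$, the right side of \eqref{eqn:pairing} tends to zero as $\sigma_0\to\infty$. This contradicts \eqref{eqn:source}.
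\end{proof}

\section{Meromorphic continuation}\label{sec:mero}

In this section the flow is quiet, and $\mu$ is any translation invariant probability measure on $\Omega$. Let $\langle\,\cdot\,\rangle$ be the mean with respect to the probability measure proportional to $\xi_x(0)\,d\mu$. This measure is equivalent to $\mu$, and it is invariant when translations are parametrized by $\xi$. In particular $\langle X_\xi\rangle=0$ if $X$ and $X_\xi$ are continuous on $\Omega$. The Weyl functions, evaluated at $\xi=0$, are continuous on $\Omega\times\{\eps>0\}$.

\subsection{Kotani's identity}

We recall the computation from \cite{JM,Kotani}. The Riccati equations $\pm(m_\pm)_\xi=q-\sigma-m_\pm^2$ imply
\begin{gather*}
\mp(\log\im m_\pm)_\xi=2\re m_\pm+\frac{\eps}{\im m_\pm},\qquad (\log(m_++m_-))_\xi=m_--m_+,\\
\Big(\frac{\partial_\sigma(m_+-m_-)}{m_++m_-}\Big)_\xi=-\frac{2}{m_++m_-}-\partial_\sigma(m_++m_-).
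\end{gather*}
Take means, and let $\gamma(\sigma)=-\langle\re m_+\rangle=-\langle\re m_-\rangle$. This is the Lyapunov exponent. It is positive and harmonic, and
\[
\Big\langle\frac1{\im m_\pm}\Big\rangle=\frac{2\gamma}{\eps},\qquad
\partial_\eps\gamma=\Big\langle\frac{\im m_++\im m_-}{|m_++m_-|^2}\Big\rangle.
\]
Since $|m_++m_-|^2-|m_++\overline{m_-}|^2=4\im m_+\im m_-$, we arrive at
\begin{equation}\label{eqn:kotani}
\langle\Delta^2\rangle=4\Big(\frac\gamma\eps-\partial_\eps\gamma\Big),\quad\text{where}\quad
\Delta=\Big(\frac1{\im m_+}+\frac1{\im m_-}\Big)^{1/2}\frac{|m_++\overline{m_-}|}{|m_++m_-|}.
\end{equation}

\begin{lemma}\label{lem:defect}
For each $N>0$, if $\sigma_0$ is large enough and $e^{-N\sqrt{\sigma_0}}\leq\eps\leq\kappa_0/8$, then $\langle\Delta^2\rangle\leq C\eps^2$.
\end{lemma}

\begin{proof}
Let $\re\sigma_1$ be large and $\exp(-4N\sqrt{\re\sigma_1})\leq\im\sigma_1\leq\kappa_0$. Since the flow is quiet, Lemma~\ref{lem:hull} and \eqref{eqn:equiv} show that Proposition~\ref{prop:weyl} applies at $\sigma_1$ to every element of $\Omega$. The difference between $\log|f_+|_{\sigma_1}$ and $\int_0^\xi\re m_+$ is bounded. Birkhoff's theorem therefore gives
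\[
0<\gamma(\sigma_1)\leq C\im\sigma_1.
\]
This holds in the closed upper half disc of radius $\kappa_0/2$ centered at $\sigma_0+i\eps^3$. There we write $\gamma=\gamma_1+\gamma_2$, with $\gamma_1$ and $\gamma_2$ bounded and harmonic, $\gamma_1=0$ on the diameter, and $\gamma_2=0$ on the arc. Then $0\leq\gamma_2\leq C\eps^3$, so $\gamma_2/\eps$ and $\partial_\eps\gamma_2$ are $O(\eps^2)$ at $\sigma_0+i\eps$. By odd reflection, $\gamma_1(\sigma_0+i\eps^3+it)=c_1t+O(t^3)$, with $t$ derivative $c_1+O(t^2)$ and $|c_1|\leq C$. Take $t=\eps-\eps^3$ and use \eqref{eqn:kotani}.
\end{proof}

\subsection{Continuation of the solutions}

\begin{lemma}\label{lem:mero}
For $\mu$-almost every element of $\Omega$ there is an entire function $\mathcal D\not\equiv0$ with the following property. If $f(\xi,\sigma)$ solves $Hf=\sigma f$ with Cauchy data at $\xi=0$ independent of $\sigma$, then $\mathcal D(\xi)f(\xi,\sigma)$ extends to an entire function on $\CC^2$.
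\end{lemma}

\begin{proof}
\emph{Step 1. The reflection coefficient.} At $\xi=0$ define
\[
m(k)=\pm m_\pm(k^2)\quad\text{for }\pm\im k>0,\qquad \varrho(k)=\frac{m(k)-ik}{m(k)+ik},
\]
where $m_\pm(\overline\sigma)=\overline{m_\pm(\sigma)}$. In each open quadrant $\im m$ has the sign of $\re k$. So $\varrho$ is holomorphic there and $|\varrho|\leq1+2|k|/|\re k|$. Also $\varrho(-\overline k)=\overline{\varrho(k)}$.

For $\im k>0$, the Riccati equation for $X=m_+-ik$ reads
\[
X(\xi)=-\int_0^\infty e^{2ikt}(q-X^2)(\xi+t)\,dt.
\]
Integrate the term with $q$ by parts and apply the contraction principle, and argue likewise for $\im k<0$. This gives $m=ik+O(1/|k|)$ as $|k|\to\infty$ with $|\im k|$ bounded below, uniformly in $\xi$. Hence $\varrho=O(|k|^{-2})$ there, and $\varrho$ is holomorphic in $|\im k|\geq y_0$ for some $y_0$.

Let $k=t+iy$ with $t$ large and $0<y\leq1$, and evaluate $m_\pm$ and $\Delta$ at $k^2$. Then
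\[
\varrho(k)-\varrho(\overline k)=-\frac{2ik}{m_++ik}-\frac{2i\overline k}{\overline{m_-+ik}}.
\]
We have $|m_\pm+ik|\geq c(|m_\pm|+t)$, and by the definition of $\Delta$,
\[
|m_++\overline{m_-}|\leq\Delta\,|m_++m_-|\min_\pm|m_\pm|^{1/2}\leq2\Delta\,(|m_+|+t)(|m_-|+t).
\]
Hence $|\varrho(k)-\varrho(\overline k)|\leq Ct(\Delta+y)$. For $y=e^{-Nt}$, Lemma~\ref{lem:defect} bounds the mean of this by $Ct^2e^{-Nt}$. By Fubini's theorem, almost every element of $\Omega$ satisfies
\begin{equation}\label{eqn:jump}
\int_1^\infty|\varrho(t+ie^{-Nt})-\varrho(t-ie^{-Nt})|\,e^{(N-1)t}\,dt<\infty\quad\text{for all integers }N\geq2.
\end{equation}
We fix such an element.

\emph{Step 2. Its Fourier transform.} Let
\[
R(\xi)=\frac1{2\pi}\int_{\im k=y_0}\varrho(k)e^{-ik\xi}\,dk.
\]
This is continuous and vanishes for $\xi\leq0$. For $\xi>0$ the same integral over $\im k=-y_0$ vanishes, and we subtract it. In $|\re k|\geq1$ we move the two lines to the curves $\im k=\pm e^{-N|\re k|}$. The vertical segments at infinity contribute nothing, by dominated convergence.

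The compact part of the new contour gives an entire function of $\xi$. On the remainder we pair $k$ with $\overline k$. With $t=|\re k|$, the paired integrand is
\[
O\big((|\varrho(k)-\varrho(\overline k)|+e^{-Nt})e^{t|\im\xi|}\big),
\]
locally uniformly in $\xi\in\CC$. By \eqref{eqn:jump}, the restriction of $R$ to $\xi>0$ extends holomorphically to $|\im\xi|<N-1$ for every $N$. It thus extends to an entire function $R_*$.

\emph{Step 3. The Marchenko equation.} Let $e(\xi,k)$ solve $He=k^2e$ with Cauchy data $(1,ik)$ at $0$. By \cite[Section 1.2]{Marchenko} there is a continuous kernel $K$, independent of $k$, such that
\begin{equation}\label{eqn:transform}
e(\xi,k)=e^{ik\xi}+\int_{-\xi}^\xi K(\xi,y)e^{iky}\,dy.
\end{equation}
Fix $\xi>0$ and let $\im k\geq y_0$. Then
\[
e(\xi,k)-\varrho(k)e(\xi,-k)=\frac{2ik}{m+ik}\,\frac{f_+(\xi)}{f_+(0)}=e^{ik\xi}(1+O(1/|k|)).
\]
By the Paley--Wiener theorem, the left side minus $e^{ik\xi}$ is the Fourier transform of a function supported in $y\geq\xi$. Therefore
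\[
K(\xi,y)=R(\xi+y)+\int_{-y}^\xi K(\xi,t)R(y+t)\,dt\quad\text{for }|y|<\xi.
\]
In other words, $X(y)=K(\xi,\xi y)$ solves
\[
X(y)-\xi\int_{-y}^1R_*(\xi(y+t))X(t)\,dt=R_*(\xi(1+y)),\qquad -1\leq y\leq1.
\]
The integral operator is compact on $C[-1,1]$, entire in $\xi$, and zero at $\xi=0$. By the analytic Fredholm theorem, $X$ extends from small $\xi>0$ to a meromorphic function of $\xi\in\CC$ with values in $C[-1,1]$. Let $\mathcal D$ be an entire function that cancels its poles. By \eqref{eqn:transform}, $\mathcal D(\xi)e(\xi,k)$ is entire in $(\xi,k)$. The fundamental solutions $(e(\xi,k)+e(\xi,-k))/2$ and $(e(\xi,k)-e(\xi,-k))/(2ik)$ are even in $k$, and the lemma follows.
\end{proof}

\subsection{Continuation of the flow}

We call a flow \emph{meromorphic} if $\Phi$, $W$, $Y$, and $a^{1/2}$, regarded on the surface as functions of $\xi$, extend meromorphically to $\CC$.

\begin{proposition}\label{prop:mero}
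Almost every element of $\Omega$, with respect to $\mu$, is meromorphic.
\end{proposition}

\begin{proof}
Take an element as in Lemma~\ref{lem:mero}. Then $\varphi_\pm$ and $a^{-1/2}=\varphi_+\varphi_-=\tau_\xi$ are meromorphic. For two solutions $f_j=f_j(\xi,\sigma_j)$ as in that lemma,
\[
(\sigma_1-\sigma_2)f_1f_2=(f_1(f_2)_\xi-(f_1)_\xi f_2)_\xi.
\]
So $f_1f_2$ has no residues when $\sigma_1\neq\sigma_2$, and by continuity for all $\sigma_1,\sigma_2$. The same then holds for its derivatives in $\sigma_1$ and $\sigma_2$. In particular $\varphi_+\varphi_-$ has no residues, and $\tau$ is meromorphic.

The conjugate of the last equation in \eqref{def:a} is
\[
w_\tau+i=iaw,
\]
which is Euler's equation for a surface particle, in the form used by John \cite{John}. Let $g_-=\varphi_-(w+i\tau)$ and $g_+=\varphi_+(W-i\tau)$. Then $\varphi_-^2(w+i\tau)_\xi=iwe^{-is}$, and the $\xi$ derivative of this is $\varphi_-^2$. Hence $Hg_-=-\varphi_-$, and $Hg_+=-\varphi_+$ by conjugation. It follows that each of $g_\pm$ has the form $f_1+\partial_\sigma f_2$ at $\sigma=0$. So $g_\pm$, $w$, $W$, and $Y$ are meromorphic, and $g_+g_-$ has no residues. Finally $\Phi_\tau=Y$, and $Y_\tau=i(w-W)$ by \eqref{eqn:Y}. These give
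\[
g_+g_-=\big(2\Phi-\tau Y+\tfrac13\tau^3\big)_\xi,
\]
so $\Phi$ is meromorphic.
\end{proof}

\section{Meromorphic flows over a flat bed}\label{sec:rigid}

\begin{proposition}\label{prop:rigid}
A recurrent meromorphic flow over the flat bed is uniform.
\end{proposition}

We suppose throughout this section that such a flow is not uniform. We construct an entire function $u$, and we show that its set of critical values is both finite and infinite.

\subsection{The Riemann surface of the velocity}

Since $W$ is real on the bed, it extends by reflection to a zero-free holomorphic function in $-2-\rho_0<\beta<\rho_0$. Near the real axis,
\begin{equation}\label{eqn:reflect}
Y(\Phi)=W(\Phi)W(\Phi-2i).
\end{equation}
The derivative $W'$ has infinitely many zeros on the bed. Otherwise $W(\alpha-i)$ would be eventually monotone, hence convergent, and recurrence would make it constant.

Let $\cR$ be the Riemann surface of the function $W(\Phi)$, with its poles and algebraic branch points included \cite{Weyl}. Its points are the germs of injective parametrized curves $(\Phi,W)$, with meromorphic components and up to reparametrization, that are reached by analytic continuation. Both $\Phi$ and $W$ are meromorphic on $\cR$. The strip $S=\{-2<\beta<0\}$, with the physical branch of $W$, is an open subset of $\cR$.

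The meromorphic curve $\xi\mapsto(\Phi,W)$ lifts to a nonconstant holomorphic map
\[
u:\CC\to\cR.
\]
So the universal cover of $\cR$ is not the disc. Also $\cR$ is not compact, because $dW$ has infinitely many zeros. By the uniformization theorem we may identify $\cR$ with $\CC$ or $\CC\setminus\{0\}$. Then $u$ is an entire function. We denote the coordinate on $\cR$ by $p$. On $S$ it is a univalent function $p(\Phi)$.

Put $t=a^{1/2}$. By \eqref{def:a} and \eqref{eqn:Y}, the identities
\begin{equation}\label{eqn:system}
\Phi_\xi=\frac Yt,\qquad Y_\xi=\frac it\Big(\frac YW-W\Big),\qquad Wt^2=1+iYW'
\end{equation}
hold between meromorphic functions of $\xi\in\CC$.

\subsection{The fibers of $u$}

\begin{lemma}\label{lem:finite}
The function $u$ has finitely many critical values.
\end{lemma}

\begin{proof}
We may assume that $u$ is transcendental.

\emph{Step 1. A relation on each fiber.} Let $p\in S$ with $W'(p)\neq0$, and let $u(\xi_0)=p$. Near $\xi_0$ the function $\Phi$ is holomorphic, and $W=W(\Phi)$ is the physical branch. The function $Y$ has no pole at $\xi_0$, since otherwise $Y_\xi=i(1/W-W/Y)\Phi_\xi$ would be holomorphic there. So $t(\xi_0)$ is finite. It is not zero, since otherwise $Y(\xi_0)\neq0$ and $\Phi_\xi$ would have a pole.

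The last equation of \eqref{eqn:system} and its derivative give
\begin{equation}\label{eqn:t}
Y=\frac{Wt^2-1}{iW'},\qquad 2Wt\,t_\xi=iW'Y_\xi+(iYW''-W't^2)\Phi_\xi.
\end{equation}
By \eqref{eqn:system} and \eqref{eqn:t}, at $\xi_0$ we have
\[
u_\xi=A_1(p,t),\qquad u_{\xi\xi}=A_2(p,t).
\]
Here $A_1$ and $A_2$ are fixed Laurent polynomials in $t$. Their coefficients are meromorphic on $S$ and holomorphic where $W'\neq0$. To find their leading terms as $t\to\infty$, note that
\[
\Phi_\xi=\frac{Wt}{iW'}+O(t^{-1}),\qquad \frac{t_\xi}{t}=\frac12\Big(\frac{W''}{W'}-\frac{W'}{W}\Big)\Phi_\xi+O(1),\qquad \Phi_{\xi\xi}=\frac{Y_\xi-\Phi_\xi t_\xi}{t}.
\]
It follows that
\begin{equation}\label{eqn:leading}
A_1=\frac{p'W}{iW'}\,t+O(1),\qquad \frac{A_2}{A_1^2}\to\ell(p):=\frac1{p'}\Big(\frac{p''}{p'}+\frac{W'}{2W}-\frac{W''}{2W'}\Big).
\end{equation}
The function $\ell$ has a pole at every zero of $W'$ in $S$. So it has infinitely many poles.

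\emph{Step 2. An algebraic differential equation.} The rational curves $t\mapsto(A_1,A_2)$ have bounded degree. Hence there is $d$ such that, for each $p$ as in Step 1, some nonzero polynomial $\Gamma_p(X_1,X_2)$ of degree at most $d$ vanishes at $(u_\xi,u_{\xi\xi})$ on the whole fiber $u^{-1}(p)$.

Let $M=(d+1)(d+2)/2$ and $n=d+2$, and choose $Mn$ distinct such points $p_j$. Consider polynomials $\Gamma(p,X_1,X_2)$ of degree at most $(M-1)n$ in $p$ and at most $d$ in $(X_1,X_2)$. They form a space of dimension $M(M-1)n+M$. The requirement that $\Gamma(p_j,\cdot)$ be a scalar multiple of $\Gamma_{p_j}$ for all $j$ imposes $M(M-1)n$ linear conditions. So some $\Gamma\neq0$ meets it. The entire function $Z=\Gamma(u,u_\xi,u_{\xi\xi})$ vanishes on all the fibers $u^{-1}(p_j)$.

Suppose that $Z\not\equiv0$. Let $T$ and $\overline N$ be the Nevanlinna characteristic and the reduced counting function. The two main theorems and the lemma on the logarithmic derivative \cite{Nevanlinna} give
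\[
(Mn-1-o(1))\,T(u)\leq\sum_j\overline N(u,p_j)\leq T(Z)+O(1)\leq((M-1)n+d+o(1))\,T(u),
\]
as the radius tends to infinity outside a set of finite measure. This is impossible because $n>d+1$. Hence $\Gamma(u,u_\xi,u_{\xi\xi})\equiv0$.

\emph{Step 3. Finiteness.} Give $X_1$ weight $1$ and $X_2$ weight $2$, and let $\Gamma_*$ be the part of $\Gamma$ of highest weight $e$. By \eqref{eqn:leading}, the coefficient of $t^e$ in $\Gamma(p,A_1,A_2)$ is
\[
\Big(\frac{p'W}{iW'}\Big)^e\,\Gamma_*(p,1,\ell(p)).
\]
This does not vanish identically, because a function with infinitely many poles satisfies no nontrivial polynomial equation over $\CC[p]$. So there is a disc of values $p\in S$, free of zeros of $W'$, for which $\Gamma(p,A_1,A_2)$ is a nonzero Laurent polynomial in $t$. For these $p$, the function $t$ takes finitely many values on $u^{-1}(p)$.

Near any point of such a fiber, \eqref{eqn:system} and \eqref{eqn:t} give one and the same regular autonomous system for $(\Phi,Y,t)$, with initial values determined by $p$ and $t$. Two points of the fiber with equal $t$ therefore differ by a period of $u$. So the fiber is a finite union of cosets of the group of periods.

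By Picard's great theorem this group is not trivial, since $u$ is transcendental. Since $u$ is entire and not constant, the group is $\omega\mathbb Z$ for some $\omega\neq0$. Thus $u$ is a holomorphic function of $e^{2\pi i\xi/\omega}\in\CC\setminus\{0\}$ which takes each value in a disc finitely often. By Picard's theorem again, it is a Laurent polynomial. It therefore has finitely many critical values.
\end{proof}

\subsection{Branch points below the surface}

\begin{lemma}\label{lem:infinite}
The function $u$ has infinitely many critical values.
\end{lemma}

\begin{proof}
\emph{Step 1. A zero of $Y$.} Suppose that $W$ is holomorphic and zero-free near the closed strip $-2n\leq\beta\leq0$. This is so for $n=1$. Solve \eqref{eqn:Y} downward along each vertical segment of the strip, starting at the real axis. Since $(Y^2)'=2i(Y/W-W)$, the solution stays bounded and $Y^2$ is Lipschitz on the segment. So either $Y$ tends to zero at some point, or it extends without zeros to the whole closed segment. If the latter happens on every segment, then $Y$ is holomorphic and zero-free near the closed strip. In that case \eqref{eqn:reflect} extends $W$, and we may replace $n$ by $n+1$.

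We claim that this process stops. Otherwise, by reflection in the bed, $W$ and $w=W(\cdot-2i)$ are entire and zero-free. Let $A=1/(W^2w)$ and $B=1/(Ww^2)$. Since $AB=Y^{-3}$, equation \eqref{eqn:Y} becomes
\[
A-B=\phi,\qquad\text{where}\quad\phi=\frac i3\Big(\frac{A'}A+\frac{B'}B\Big).
\]
Differentiating and eliminating $B$, we find
\[
\Big(\frac{A'}A-\frac{B'}B\Big)A=\phi'-\frac{B'}B\,\phi.
\]
If $A'/A\not\equiv B'/B$, the lemma on the logarithmic derivative bounds $T(A)+T(B)$ by a constant times its own logarithm plus the logarithm of the radius, outside a set of radii of finite measure. Then $A$ and $B$ are polynomials without zeros, hence constant. If $A'/A\equiv B'/B$, then $B/A$ is constant, and the equation says that $(1/A)'$ is constant. Since $1/A$ has no zeros, $A$ and $B$ are again constant. So $W^3=B/A^2$ is constant and the flow is uniform. This proves the claim.

Let $n$ be the stage at which the process stops. There is then a vertical segment $I$, from the real axis to a point $\Phi_0$, near which $W$ is holomorphic and zero-free, and along which $Y\neq0$ until $Y\to0$ at $\Phi_0$. Near $(Y,\Phi)=(0,\Phi_0)$ we write \eqref{eqn:Y} as the regular equation
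\begin{equation}\label{eqn:inverse}
\frac{d\Phi}{dY}=\frac{Y}{i(Y/W-W)}.
\end{equation}
So there $\Phi$ is a holomorphic function of $Y$, with a critical point at $Y=0$.

\emph{Step 2. Recurrence of the zero.} There are $\alpha_j\to+\infty$ such that $W_j=W(\cdot+\alpha_j)\to W$ and $Y_j=Y(\cdot+\alpha_j)\to Y$, locally uniformly in their original strips. Apply continuous dependence for \eqref{eqn:Y}, together with \eqref{eqn:reflect}, at each of the $n-1$ completed stages. For large $j$ this continues $W_j$ to a fixed thin rectangle around $I$, where it converges to $W$.

Next apply continuous dependence for \eqref{eqn:Y} along most of $I$, and for \eqref{eqn:inverse} near its end. It shows that $Y_j$ continues along a path in the rectangle to a zero $\Phi_j$, with $\Phi_j\to\Phi_0$. There $\Phi$ is a holomorphic function of $Y_j$ with a critical point.

Translate this path by $\alpha_j$, and deform it slightly to avoid the zeros of $a$. Continue $\xi(\Phi)$ along it by
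\[
d\xi=\frac{t\,d\Phi}{Y}=\frac{t\,dY}{i(Y/W-W)}.
\]
At the end of the path $t^2=1/W\neq0$. So $\xi$ has a finite limit $\xi_j$, and $Y$ is a local coordinate at $\xi_j$. By the identity theorem, the meromorphic curve $(\Phi,W)(\xi)$ agrees with the continued graph of $W$ all along the path. Near $\xi_j$, therefore, $W$ is a holomorphic function of $\Phi$. This means that $\Phi$ is a local coordinate on $\cR$ at $u(\xi_j)$. Since $\Phi_\xi(\xi_j)=0$, the point $u(\xi_j)$ is a critical value. The values $\Phi_j+\alpha_j$ of $\Phi$ at these points are unbounded, so infinitely many of the points are distinct.
\end{proof}

Lemmas~\ref{lem:finite} and \ref{lem:infinite} contradict each other. This proves Proposition~\ref{prop:rigid}.

\section{Instability of steady flows}\label{sec:thms}

\begin{theorem}[Steady waves over a flat bed]\label{thm:main}
For every steady flow over the flat bed, exactly one of the following holds.
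\begin{enumerate}
\item The flow is uniform or a solitary wave, and $\spec(\cL)\cap\{\re\lambda>0\}$ is bounded.
\item The flow is unstable at high frequency, in the sense of Definition~\ref{def:stable}.
\end{enumerate}
In particular, a spectrally stable flow is uniform or a solitary wave.
\end{theorem}

\begin{proof}
The alternatives exclude each other. Suppose that the flow is quiet. It satisfies the Taylor sign condition by Lemma~\ref{lem:analytic}. Its limits at $+\infty$ form a compact invariant subset of $\Omega$, which carries an invariant probability measure by the Krylov--Bogolyubov theorem. Almost every element is recurrent, by Poincar\'e's theorem, and meromorphic, by Proposition~\ref{prop:mero}. Such an element is uniform by Proposition~\ref{prop:rigid}. The same argument applies at $-\infty$. Lemma~\ref{lem:solitary} and Proposition~\ref{prop:solitary} now give (1).
\end{proof}

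\begin{remark*}
The exponent $1/2$ in Definition~\ref{def:stable} is the natural one. For a small Stokes wave, the $p$th isola has frequency of order $p^2$, and its size is generically of the order of the $p$th power of the amplitude \cite{BCMV}.
\end{remark*}

Next let $h$ have compact support. The \emph{drag} on this obstacle is $\int P(x,h(x))h_x\,dx$. A uniform flow with Bernoulli constant $r$ has a depth $d$ satisfying $d+1/(2d^2)=r$. When such depths exist there are at most two of them, and we call them $d_-\leq d_+$.

\begin{corollary}[Wave resistance implies instability]\label{cor:drag}
A steady flow past a compactly supported obstacle is unstable at high frequency unless all its limits at $\pm\infty$ are uniform flows or solitary waves. In that case its drag is
\[
0\quad\text{or}\quad\pm\frac{(d_+-d_-)^3}{2(d_++d_-)}.
\]
\end{corollary}

\begin{proof}
Suppose that the flow is quiet. Its limits at $\pm\infty$ have a flat bed, and they are quiet by Lemma~\ref{lem:hull}, which does not use the Taylor sign condition. By Theorem~\ref{thm:main} they are uniform or solitary.

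The flow force $\mathcal S(x)=\int_h^\zeta(P+\Psi_y^2)\,dy$ satisfies $\mathcal S_x=-P(x,h)h_x$. So it is constant on each side of the obstacle, and the drag is $\mathcal S(-\infty)-\mathcal S(+\infty)$. Passing to a limit of translates, we see that each of these constants equals $d^2/2+1/d$ with $d\in\{d_-,d_+\}$. The formula follows from $2d_+^2d_-^2=d_++d_-$.
\end{proof}

\begin{theorem}[Rough beds]\label{thm:rough}
Let $h$ be a stationary ergodic random function which, almost surely, has finite $C^{2+\theta}(\R)$ norm and is real analytic on no interval. Then, almost surely, every steady flow over $h$ that satisfies the Taylor sign condition is unstable at high frequency.
\end{theorem}

\begin{proof}
By ergodicity the norm of $h$ is almost surely constant, so the law of $h$ lives on a compact subset of $C^2_{\rm loc}$. By Birkhoff's theorem, for almost every $h$ the empirical measures of the translates $h(\cdot+x)$, $0<x<X$, converge weakly to this law as $X\to\infty$.

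Suppose that a quiet flow with $\inf a>0$ exists over such an $h$. Let $\mu$ be a weak limit point of the corresponding empirical measures on $\Omega$. It is invariant, and under $\mu$ the bed has the law of $h$. By Proposition~\ref{prop:mero}, some element of $\Omega$ is meromorphic and has a nowhere analytic bed.

Gross's star theorem \cite{Nevanlinna} states that a regular branch of the inverse of a meromorphic function on $\CC$ continues analytically along almost every ray from its center. Apply it to the branch $\xi(\Phi)$ at $\Phi=0$, along a ray that crosses $\beta=-1$. Then $W(\xi(\Phi))$ continues $W$ meromorphically across a point of the bed. Since $W^{\pm1}$ are bounded in the fluid, $z$ is holomorphic at that point, with $\re z'>0$. So $h$ is analytic on an interval, a contradiction.
\end{proof}

\begin{remark*}
The flows in Theorem~\ref{thm:rough} are plentiful. The implicit function theorem gives one near each uniform flow of depth $d<1$, over any bed of small enough $C^{2+\theta}$ norm.
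\end{remark*}

\appendix

\section{Proof of Lemma~\ref{lem:solitary}}\label{A:solitary}

Assume that the flow is not uniform. Let $d$ be the depth of a uniform limit at $+\infty$, and in this appendix let $c=1/d$ be its speed. In the strip $-1\leq\beta\leq0$ define
\[
v=y-d(\beta+1),\qquad \Xi(\alpha,\beta)=\int_{-1}^\beta\re\frac{(W-c)^2}{W}\,d\beta_1.
\]
The second function is an irrotational version of the flow force flux function of \cite{KLW}. Both are bounded and harmonic, and both vanish on the bed.

On the surface $Y=c^2-2v$, and $\Xi_\alpha=\im(W+c^2z')=2vv_\alpha$. So $\Xi-v^2$ is constant there, and the uniform limit shows that the constant is zero. Since $v^2$ is subharmonic,
\begin{equation}\label{eqn:Xi}
\Xi=v^2\quad\text{at }\beta=0,\qquad v^2\leq\Xi\quad\text{in the strip}.
\end{equation}
Poisson's formula for $\Xi_\beta$ on the bed gives
\begin{equation}\label{eqn:poisson}
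\frac{(W-c)^2}{W}(\alpha-i)=\frac\pi4\int\frac{v(\alpha_1,0)^2}{\cosh^2(\pi(\alpha-\alpha_1)/2)}\,d\alpha_1>0.
\end{equation}

\emph{Step 1. We have $d\neq1$.} Suppose that $d=1$, and let $\mathcal K=D\coth D$. On the surface $\Xi_\beta=\mathcal K(v^2)$, while also $\Xi_\beta=(Y+1)x_\alpha-2$ with $x_\alpha=1+\mathcal Kv$. Hence
\[
\mathcal K(v^2)+2v\mathcal Kv=2(\mathcal K-1)v.
\]
We test this with $\chi=\operatorname{sech}(\delta\alpha)$, where now $\delta\to0$. By Green's identity and Poincar\'e's inequality in $\beta$,
\[
\int\chi v\mathcal Kv\,d\alpha=\iint\big(\chi|\nabla v|^2-\tfrac12\chi_{\alpha\alpha}v^2\big)\,d\alpha\,d\beta\geq0.
\]
Moreover
\[
|(\mathcal K-1)\chi(\alpha)|=\frac\pi8\Big|\int\frac{2\chi(\alpha)-\chi(\alpha+t)-\chi(\alpha-t)}{\sinh^2(\pi t/2)}\,dt\Big|\leq C\delta^2\chi(\alpha).
\]
So $\int\chi v^2\leq C\delta^2\int\chi|v|$ on the surface, whence $\int\chi v^2\leq C\delta^3$. Thus $v=0$ and the flow is uniform, contrary to assumption.

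\emph{Step 2. On the bed, $|W-c|$ has no arbitrarily small critical values.} Suppose that $W'(\alpha_j-i)=0$ and $\nu_j=W(\alpha_j-i)-c\to0$. Let $v_j=v(\cdot+\alpha_j)/\nu_j$. By \eqref{eqn:Xi}, \eqref{eqn:poisson}, and Poisson's formula for $\Xi$,
\[
\iint_{|\alpha-n|<2}v_j^2\,d\alpha\,d\beta\leq Ce^{\pi|n|}\quad\text{for all }n\in\mathbb Z.
\]
Bernoulli's condition $Y|z'|^2=1$ can be written as
\[
(Yv_\alpha)\,v_\alpha+Y(d+x_\alpha)\,v_\beta=2d^2v\quad\text{at }\beta=0.
\]
We regard this as a linear, uniformly oblique condition with coefficients bounded in $C^{1+\theta}$. By local Schauder estimates, a subsequence of $v_j$ converges in $C^2_{\rm loc}$ of the closed strip. The limit $v_\infty$ is harmonic, is $O(e^{\pi|\alpha|/2})$, vanishes on the bed, and satisfies $\partial_\beta v_\infty=d^3v_\infty$ on the surface. On the bed $v_\beta=1/W-d$. So there $\partial_\beta v_\infty$ does not change sign, by \eqref{eqn:poisson}, and at $\alpha=0$ it is nonzero and has zero derivative.

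We separate variables. The lowest eigenvalue of $-\partial_\beta^2$ with these boundary conditions is $\kappa^2$, where $\kappa\cot\kappa=d^3$. All other eigenvalues exceed $\pi^2$, and the growth bound excludes them. Hence $v_\infty$ is a nonzero multiple of
\[
\cosh(\kappa\alpha)\sin(\kappa(\beta+1)).
\]
If $d>1$, then $\kappa$ is imaginary and $\partial_\beta v_\infty$ changes sign on the bed, a contradiction. If $d<1$, then $0<\kappa<\pi/2$. We divide $\Xi(\alpha_j,0)=v(\alpha_j,0)^2$ by $\nu_j^2$ and use $(W-c)^2/W=c^2W(v_\beta+iv_\alpha)^2$. In the limit,
\[
c^3\kappa^2\int_0^1\cos^2(\kappa t)\,dt=\sin^2\kappa.
\]
Since $c^3=\tan\kappa/\kappa$, this says that $\kappa=\sin\kappa\cos\kappa$, which is false.

\emph{Step 3. Conclusion.} On the bed, $|W-c|$ is positive and has lower limit zero at $+\infty$. If it did not tend to zero, it would have arbitrarily small local minima, contrary to Step 2. So it tends to zero, and $\zeta\to d$ at $+\infty$ by \eqref{eqn:poisson}. Likewise $\zeta$ has a limit $d_1$ at $-\infty$.

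Letting $\alpha\to-\infty$ in the first identity of \eqref{eqn:Xi} gives $(d-d_1)^2=d^2d_1(d-d_1)^2$. The same holds with $d$ and $d_1$ exchanged. If $d\neq d_1$, then $d^2d_1=d_1^2d=1$, which forces $d=d_1$. Hence $d=d_1$, and the flow is a solitary wave. \qed

\end{document}
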